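\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Boundary Hessian estimates for Hessian quotient equations]
{Boundary Hessian estimates for Hessian quotient equations
with boundary data of optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a local boundary Hessian estimate for $k$-convex solutions of
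$\s_k(D^2u)/\s_\ell(D^2u)=f$, for all $0\leq\ell<k\leq n$ and positive $f\in C^{1,1}$,
when the boundary and the boundary values are only $C^{2,\mathrm{Dini}}$
and the tangential Hessian is nondegenerate.
It yields necessary and sufficient conditions for the classical solvability
of the Dirichlet problem with $C^{2,\alpha}$ data and with $C^3$ data.
The proof combines barriers on thin boxes at all scales with a Pogorelov-type inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Hessian estimates up to the boundary for
\begin{equation}\label{eq.quotient}
\frac{\s_k(D^2u)}{\s_\ell(D^2u)}=f(x)>0
\quad\text{in}\ \Om\subset\R^n,
\end{equation}
where $n\geq2$ and $0\leq\ell<k\leq n$.
We write $\s_j(A)$ for the $j$-th elementary symmetric function
of the eigenvalues of a symmetric matrix $A$, with $\s_0=1$ and $\s_{-1}=0$, and
\[
\Gamma_k:=\{A:\s_1(A)>0,\dots,\s_k(A)>0\}.
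\]
A $C^2$ function is $k$-convex if its Hessian lies in $\Gamma_k$.
A \emph{subsolution} is a $k$-convex function with $\s_k/\s_\ell\geq f$.
A \emph{supersolution} is a $C^2$ function satisfying $\s_k/\s_\ell\leq f$
wherever its Hessian lies in $\Gamma_k$.

For $x\in\p\Om$, let $B_u(x)$ be the restriction of $D^2u(x)$ to $T_x\p\Om$.
It is determined by the boundary values and the first normal derivative of $u$.
For $0<\delta\leq1$, we call $u$ \emph{$\delta$-nondegenerate} at $x$ if the matrix
$\big(B_u(x)\oplus\delta^{-1}\big)-\delta I$ lies in $\Gamma_k$
and its quotient $\s_k/\s_\ell$ is at least $f(x)$.
This holds for some $\delta$ exactly when
\begin{equation}\label{eq.nondegenerate}
B_u(x)\in\Gamma_{k-1}
\quad\text{and}\quad
\s_{k-1}(B_u(x))>f(x)\,\s_{\ell-1}(B_u(x)).
\end{equation}
Every $k$-convex solution in $C^2(\ol\Om)$ satisfies \eqref{eq.nondegenerate}.

Let $d$ be the signed distance to $\p\Om$, positive in $\Om$.
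Let $\om$ be a concave modulus of continuity with $\om(r)\geq r$ and
$\int_0^1\om(r)r^{-1}dr<\infty$.
We denote by $C^{2,\om}$ the space of $C^2$ functions
whose second derivatives have modulus of continuity $C\om$.

\begin{theorem}\label{thm.local}
Let $0\leq\ell<k\leq n$, $0\in\p\Om$ and $d\in C^{2,\om}(B_{R_0})$.
Let $u\in C^4(\Om\cap B_{R_0})\cap C^2(\ol\Om\cap B_{R_0})$
be a $k$-convex solution of \eqref{eq.quotient}. Assume that
\begin{enumerate}
\item[(i)] there is a subsolution $\ul u\in C^{2,\om}(\ol\Om\cap B_{R_0})$
with $\ul u\leq u$, and $\ul u=u$ on $\p\Om\cap B_{R_0}$;
\item[(ii)] $u$ is $\delta$-nondegenerate on $\p\Om\cap B_{R_0}$.
\end{enumerate}
Then
\[
|D^2u|\leq C\quad\text{in}\ \ol\Om\cap B_{r_0},
\]
where $C$ and $r_0>0$ depend only on
$n$, $k$, $\delta$, $\om$, $R_0$, $\inf f$, $\|f\|_{C^{1,1}}$,
$\|d\|_{C^{2,\om}}$, $\|\ul u\|_{C^{2,\om}}$ and $\|u\|_{C^1}$.
\end{theorem}

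On a flat boundary $\{x_n=0\}$, condition (ii) involves the boundary values alone.
It then implies (i) in a smaller ball,
with $\ul u=u(x',0)-Cx_n+x_n^2/(2\delta)$.

Our other two results concern the Dirichlet problem
\begin{equation}\label{eq.Dirichlet}
\frac{\s_k(D^2u)}{\s_\ell(D^2u)}=f,\quad D^2u\in\Gamma_k\quad\text{in}\ \Om,
\qquad u=\vp\quad\text{on}\ \p\Om.
\end{equation}
In both, $\Om$ is bounded, $0<f\in C^{1,1}(\ol\Om)$, $0<\alpha<1$ and $0\leq\ell<k\leq n$.
The domain is uniformly $(k-1)$-convex
if the second fundamental form of $\p\Om$ lies in $\Gamma_{k-1}$.

\begin{theorem}\label{thm.Schauder}
Let $\p\Om$ and $\vp$ be of class $C^{2,\alpha}$.
Then \eqref{eq.Dirichlet} has a solution in $C^{2,\alpha}(\ol\Om)$
if and only if there are a subsolution $\ul u$ and a supersolution $\ol u$
in $C^{2,\alpha}(\ol\Om)$, both equal to $\vp$ on $\p\Om$,
such that $\ol u$ satisfies \eqref{eq.nondegenerate} on $\p\Om$.

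In particular, on every uniformly $(k-1)$-convex $C^{2,\alpha}$ domain,
the problem $\s_k(D^2u)=f$, $u|_{\p\Om}=0$
has a $k$-convex solution in $C^{2,\alpha}(\ol\Om)$.
\end{theorem}

\begin{theorem}\label{thm.C3}
Let $\p\Om$ and $\vp$ be of class $C^3$.
Then \eqref{eq.Dirichlet} has a solution in $C^{2,\alpha}(\ol\Om)$
if and only if there is a subsolution in $C^{2,\alpha}(\ol\Om)$ equal to $\vp$ on $\p\Om$.
This is the case for every $\vp\in C^3$ when $\Om$ is uniformly $(k-1)$-convex.
\end{theorem}

\begin{remark}\label{rmk.sharp}
The assumptions on the boundary data are optimal.
The Dini condition in Theorem \ref{thm.local} is needed already for the Laplace equation,
and Theorem \ref{thm.Schauder} asks no more of the boundary data than it gives for the solution.
For Theorem \ref{thm.C3}, consider the following variant of the examples of Wang \cite{W96}:
\[
u:=\tfrac12|x|^2-x_2+\tfrac23(x_2+x_1^2)^{3/2},
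\qquad
\Om:=\{x\in\R^2:x_2>0,\ u<0\}.
\]
Here $D^2u>I$ and $\det(D^2u-I)=1$, so $\s_2(D^2u)/\s_1(D^2u)=1$
and $\Om$ is bounded and uniformly convex.
Its boundary is smooth away from the origin.
Near the origin, the implicit function theorem represents it as
$x_2=x_1^2Y(|x_1|)$ with $Y$ smooth. Thus $\p\Om\in C^{2,1}$, while $u_{22}$ is unbounded.
Hence $C^3$ cannot be replaced by $C^{2,1}$, even for $\vp=0$.
The example also shows that (ii) cannot be dropped from Theorem \ref{thm.local},
and that the last assertion of Theorem \ref{thm.Schauder} does not extend to quotients.
\end{remark}

\begin{remark}
The proofs of Theorem \ref{thm.local} and of the equivalence in Theorem \ref{thm.Schauder}
use only concavity, ellipticity and orthogonal invariance, in the form \eqref{eq.structure} below.
They therefore apply to every equation $D^2u\in\p\mathcal K$,
where $\mathcal K$ is a smooth, orthogonally invariant convex set of matrices
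with positive definite inner normals.
\end{remark}

\medskip

The interior problem for \eqref{eq.quotient} is now well understood.
For $k-\ell\in\{1,2\}$ and constant $f$,
Wu \cite{Wu26} proved an interior Hessian estimate for $k$-convex solutions when $2k>n$,
and Qiu--Yan \cite{QY26} and Li--Wu \cite{LW26} proved it without this restriction.
Lu--Yan \cite{LY26} reached log-Lipschitz right-hand sides
by the three-point method of Hung--Liu--Trudinger \cite{HLT26}.
For $k-\ell\geq3$ there is no interior estimate,
by the examples of Pogorelov \cite{P78}, Urbas \cite{U90} and Lu \cite{Lu25}.
Theorem \ref{thm.local} shows that, near a nondegenerate piece of the boundary,
a local estimate holds whatever the value of $k-\ell$.

The Dirichlet problem was solved by Caffarelli--Nirenberg--Spruck \cite{CNS85} for $\ell=0$
and by Trudinger \cite{T95} for quotients.
Guan \cite{G94,G23} replaced the geometric conditions on the domain
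by the existence of a subsolution.
The boundary estimates in these works use four derivatives of the boundary
and of the boundary values,
whereas $C^{2,\alpha}$ data suffice for concave uniformly elliptic equations \cite{Saf89}.

For the Monge--Amp\`ere equation this loss has been removed.
Wang \cite{W96} obtained the boundary estimate for $C^3$ data
and showed that it fails for $C^{2,1}$ data.
Trudinger--Wang \cite{TW08} proved global $C^{2,\alpha}$ regularity for $C^3$ data.
Savin \cite{Sav13} proved it for $C^{2,\alpha}$ data
under a quadratic separation condition, which corresponds to \eqref{eq.nondegenerate}.
As regards the boundary data, Theorems \ref{thm.local}--\ref{thm.C3}
extend these results to all Hessian and Hessian quotient equations.
We stress that \cite{TW08,Sav13} also allow $f\in C^\alpha$,
and that we do not treat H\"older right-hand sides.

\medskip

There are two established routes to a boundary Hessian estimate.

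The first is the barrier method of \cite{CNS85,T95}.
A tangential derivative of $u$ solves the linearized equation,
and it is compared with a barrier that grows like $|x|^2$ along the boundary.
For $C^{2,\alpha}$ data, this derivative differs from an affine function
by $O(|x|^{1+\alpha})$ on the boundary, and the comparison breaks down.

The second, used in \cite{TW08,Sav13},
normalizes the sections of the solution by affine maps.
It depends on convexity and affine invariance,
and neither is available for \eqref{eq.quotient} when $k<n$.

\medskip

We follow the first route, but take from the second the idea of working in anisotropic sets.
Let $\tau$ be the size of the mixed second derivatives on the boundary.
Nondegeneracy bounds the double normal derivative by $C\tau^2$,
and a Pogorelov-type inequality (Lemma \ref{lem.Pogorelov})
carries this bound into the domain.
Consequently, after subtracting an affine function, $u$ is of order $r^2$
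on every boundary box of width $r$ and height $r/\tau$, for $r\leq c/\tau$.
These boxes take the place of the sections, and each carries a barrier of its own.
Summing the barriers over all dyadic scales (Lemma \ref{lem.key}), we obtain
\begin{equation}\label{eq.intro}
\tau\leq C+C\mu(\tau)\tau,
\qquad
\mu(\tau):=\sum_{j=1}^\infty\frac{\om(2^{-j})}{1+2^{-j}\tau}.
\end{equation}
The Dini condition gives $\mu(\tau)\to0$ as $\tau\to\infty$, so $\tau$ is bounded.

For $C^3$ data it remains to prove nondegeneracy (Lemma \ref{lem.nondegeneracy}).
We run Trudinger's argument \cite{T95} with mollified coefficients.
As in Wang's treatment of the Monge--Amp\`ere equation \cite{W96},
continuity of the third derivatives is exactly what makes the resulting error negligible.

\section{Preliminaries}

This section rewrites the equation in a normalized form
and collects three elementary lemmas.
We write $|A|$ for the operator norm, and $\nu=Dd$ for the inner unit normal.

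Set $\psi:=f^{1/(k-\ell)}$ and $Q:=(\s_k/\s_\ell)^{1/(k-\ell)}$.
On $\Gamma_k$, the function $Q$ is elliptic, concave and homogeneous of degree one,
and it vanishes on $\p\Gamma_k$; see \cite{CNS85,T95}.
For any symmetric matrix $A$ and any $z>0$, define $F(A,z)$ by
\[
A-F(A,z)I\in\Gamma_k,
\qquad
Q\big(A-F(A,z)I\big)=z.
\]
The $k$-convex solutions of \eqref{eq.quotient} are then the solutions of
\begin{equation}\label{eq.F}
F(D^2u,\psi(x))=0,
\end{equation}
and subsolutions and supersolutions are given by $F\geq0$ and $F\leq0$.
With $F^{ij}:=\p F/\p A_{ij}$, we have
\begin{equation}\label{eq.structure}
\begin{gathered}
F\ \text{is smooth, concave in}\ (A,z),\ \text{and orthogonally invariant in}\ A,\\
(F^{ij})>0,\qquad \sum_iF^{ii}=1,\qquad F_z\ \text{is bounded}.
\end{gathered}
\end{equation}
The last property holds because $F_z=-1/\sum_iQ^{ii}$ and $\sum_iQ^{ii}\geq Q(I)$.

From now on, $F$ is any function satisfying \eqref{eq.structure},
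and $u$, $\ul u$ are as in Theorem \ref{thm.local}, for the equation \eqref{eq.F}.
Condition (ii) reads
\begin{equation}\label{eq.delta}
F\big(B_u\oplus\delta^{-1},\psi\big)\geq\delta
\quad\text{on}\ \p\Om\cap B_{R_0}.
\end{equation}
Let $K\geq1$ be a bound for
$\|u\|_{C^1}$, $\|\ul u\|_{C^{2,\om}}$, $\|d\|_{C^{2,\om}}$,
$\|\psi\|_{C^{1,1}}$, $|F(0,\psi)|$ and $|F_z|$.
Choose $\theta\in(0,1]$ such that
\[
\big(F^{ij}(A,\psi(x))\big)\geq\theta I
\quad\text{whenever}\ |A|\leq K+1.
\]
Unless stated otherwise, positive constants $c$ and $C$ depend only on
$n$, $K$, $\theta$, $\delta$, $\om$ and $R_0$.
In particular, they depend on $F$ only through $K$ and $\theta$.

Let $L:=F^{ij}(D^2u,\psi)\p_{ij}$. By concavity,
\begin{equation}\label{eq.concavity}
L(u-P)\leq-F(D^2P,\psi)
\quad\text{for every}\ P\in C^2.
\end{equation}
Also $F^{ij}(0,z)=\delta_{ij}/n$ by invariance, so $0\leq F(0,\psi)+\Delta u/n$. Thus
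\begin{equation}\label{eq.trace}
\Delta u\geq-nK,
\qquad
|D^2u|\leq C\big(1+\max\{\lambda_1,0\}\big),
\end{equation}
where $\lambda_1$ is the largest eigenvalue of $D^2u$.
If two $C^2$ functions $v$ and $w$ agree on $\p\Om$, then
\begin{equation}\label{eq.tangential}
B_v=B_w+(v-w)_\nu\,D^2d|_{T\p\Om}.
\end{equation}
In particular, $|B_u|\leq C$.
Averaging $D^2\ul u$ with its reflection in $T\p\Om$ gives
$F(B_{\ul u}\oplus\ul u_{\nu\nu},\psi)\geq0$, and hence
\begin{equation}\label{eq.sub-nondegenerate}
F(B_{\ul u}\oplus s,\psi)\geq\theta
\quad\text{on the boundary, for all}\ s\geq K+1.
\end{equation}

\medskip

The first lemma bounds the Hessian on the boundary by the square of its mixed part.
Let $b(x)$ denote the tangential component of $D^2u(x)\nu(x)$.

\begin{lemma}\label{lem.normal}
On $\p\Om\cap B_{R_0}$ we have $|D^2u|\leq C(1+|b|^2)$.
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives
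\[
D^2u\geq\Big(B_u-\frac\delta2I\Big)\oplus\Big(u_{\nu\nu}-\frac{2|b|^2}\delta\Big).
\]
If $u_{\nu\nu}\geq(1+2|b|^2)/\delta$,
then $F(D^2u,\psi)\geq\delta/2$ by \eqref{eq.delta}, contrary to \eqref{eq.F}.
The lower bound for $u_{\nu\nu}$ follows from \eqref{eq.trace} and $|B_u|\leq C$.
\end{proof}

The second lemma is the barrier of Guan; see \cite{G23}.

\begin{lemma}\label{lem.Guan}
There is $R=2^{-j_0}\geq c$ with the following property.
For every $y\in\p\Om\cap\ol{B_R}$ there is a $C^2$ function $V_y$ on $\ol\Om\cap\ol{B_{2R}}$ such that
\[
LV_y\leq-2,\qquad V_y\geq|x-y|^2,\qquad V_y(y)=0,\qquad|DV_y|\leq C.
\]
This does not require \eqref{eq.delta}, and the constants are independent of $\delta$.
\end{lemma}

\begin{proof}
Put $P:=\ul u-2Rd+d^2/2$.
In $\ol\Om\cap\ol{B_{2R}}$ we have $0\leq d\leq2R$, so $P\leq u$, with equality on $\p\Om$.
Moreover,
\[
D^2P=D^2\ul u+Dd\otimes Dd+(d-2R)D^2d.
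\]
Hence $F(D^2P,\psi)\geq\theta-2KR\geq\theta/2$ when $R$ is small.
By \eqref{eq.concavity}, we may take $V_y:=8\theta^{-1}(u-P)+|x-y|^2$.
\end{proof}

We also take $R$ so small that, for every such $y$, the set $\p\Om\cap B_{3R}(y)$
is a graph of slope at most one over $T_y\p\Om$, with $C^{2,\om}$ norm at most $C$.

\medskip

The third lemma is special to Hessian quotients
and is used only for Theorem \ref{thm.C3}.

\begin{lemma}\label{lem.quotient}
Let $F$ be the function associated with $\s_k/\s_\ell$, and let $N\geq1$.
There is $c_N=c(n,k,N)>0$ such that
\begin{equation}\label{eq.quadratic}
\p_tF(B\oplus t,z)\geq c_Nt^{-2}
\quad\text{whenever}\ |B|\leq N,\ t\geq1,\ N^{-1}\leq z\leq N.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, constants depend only on $n,k,N$.
The case $k=1$ is linear, so let $k\geq2$.
By compactness, we may assume that $t$ is large.
Put $s:=F(B\oplus t,z)$, so that $A:=(B\oplus t)-sI\in\Gamma_k$.
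Monotonicity gives $s\geq-C$, and $\tr(B-sI)>0$ gives $s\leq N$.
Hence the largest eigenvalue of $A$ is $\lambda_1=t-s$, and the others are bounded.

Write $q_j:=\s_j/\s_{j-1}$ and $\p_i:=\p/\p\lambda_i$.
Since $\sum_i\p_i\log(\s_k/\s_\ell)\leq(n-k+1)/q_k$, we have at $A$
\[
\p_tF=\frac{\p_1\log(\s_k/\s_\ell)}{\sum_i\p_i\log(\s_k/\s_\ell)}
\geq c\,q_k\,\p_1\log\frac{\s_k}{\s_\ell}.
\]
We use the inequalities
\[
\lambda_1\p_1\s_k\geq c\,\s_k,
\qquad
\p_1q_k\geq c\Big(\frac{\p_1\s_k}{\s_{k-1}}\Big)^2
\quad\text{in}\ \Gamma_k;
\]
see \cite{CW01} for the first and \cite[Section 2]{QY26} for the second.

If $\ell=0$, then $\s_k=z^k$ and $\s_{k-1}\leq Ct$. Thus $\p_tF\geq cq_k/t\geq ct^{-2}$.

If $\ell\geq1$, then $\p_tF\geq c\,\p_1q_k\geq cq_k^2t^{-2}$, because every $q_j$ is increasing.
Newton's inequalities give $q_j\leq Cq_2\leq C$ for $2\leq j\leq k$.
Since $q_{\ell+1}\cdots q_k=z^{k-\ell}$, it follows that $q_k\geq c$.
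\end{proof}

\section{The mixed derivative inequality}

The aim of this section is the inequality behind \eqref{eq.intro}.
Fix $y\in\p\Om\cap\ol{B_R}$ and numbers $\tau,N\geq1$, and assume that
\begin{equation}\label{eq.tau}
|D^2u|\leq N\tau^2\quad\text{in}\ \ol\Om\cap B_{1/(N\tau)}(y),
\qquad
|b|\leq N\tau\quad\text{on}\ \p\Om\cap B_{1/(N\tau)}(y).
\end{equation}
In this section, constants may also depend on $N$, but not on $\tau$.

Choose coordinates with origin at $y$ in which $\Om$ is locally $\{x_n>\gamma(x')\}$, with
\[
\gamma(0)=0,\qquad D\gamma(0)=0,\qquad
D^2\gamma(0)=\operatorname{diag}(\kappa_1,\dots,\kappa_{n-1}).
\]
Subtracting the same affine function from $u$ and $\ul u$,
we arrange that $u(0)=0$ and $Du(0)=0$. This does not change $V_y$.
The function
\[
g(x'):=u(x',\gamma(x'))=\ul u(x',\gamma(x'))
\]
then satisfies $\|g\|_{C^{2,\om}}\leq C$, $Dg(0)=0$ and $D^2g(0)=B_u(0)$.
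Put $U:=\Om\cap B_R(y)$.

We begin by constructing one barrier for each scale.

\begin{lemma}\label{lem.scale}
For every $0<r\leq R$ there is a continuous function $W_r:\ol U\to[0,1]$
with the following properties.
\begin{enumerate}
\item[(a)] At each $x_0\in U$, the function $W_r$ is touched from above
by a $C^2$ function $\widetilde W$ with $L\widetilde W(x_0)\leq0$.
\item[(b)] $W_r=1$ where $|x'|\geq r$.
\item[(c)] $W_r(0,x_n)\leq\dfrac{C\tau}{r(1+\tau r)}\,x_n$ for $0\leq x_n\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_0\in(0,1)$ be a small constant, to be fixed in the second case.

\textit{Case 1. $\tau r\geq c_0$.}
Take $W_r:=\min\{1,r^{-2}V_y\}$.
Lemma \ref{lem.Guan} gives (a), (b) and $W_r(0,x_n)\leq Cr^{-2}x_n$.
Since $\tau r\geq c_0$, this implies (c).

\textit{Case 2. $\tau r<c_0$.}
Put $h:=x_n-\gamma(x')$ and consider the box
\[
E:=\{|x'|<r,\ 0\leq h<r/\tau\}.
\]
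For small $c_0$, its closure lies in $B_R(y)\cap B_{1/(N\tau)}(y)$.
Along $\p\Om$, the tangential derivatives of $u_n$
are bounded by $|b|+|B_u|\leq C\tau$.
Hence $|u_n(x',\gamma(x'))|\leq C\tau r$ for $|x'|\leq r$.
Taylor's formula in the variable $x_n$ and \eqref{eq.tau} now give
\begin{equation}\label{eq.box}
|u(x)-g(x')|\leq C\tau rh+N\tau^2h^2\leq C_1\tau rh
\quad\text{in}\ \ol E.
\end{equation}
With $C_2:=C_1+1+\delta^{-1}$, define
\[
P:=g(x')-\frac\delta8|x'|^2-C_2\tau rh+\frac{h^2}{2\delta}.
\]
Since $h\leq r/\tau\leq\tau r$, it follows from \eqref{eq.box} that, in $\ol E$,
\begin{equation}\label{eq.separation}
u-P\geq\frac\delta8|x'|^2+\tau rh,
\qquad
(u-P)(0,x_n)\leq C\tau rx_n.
\end{equation}
In particular, $u-P\geq\delta r^2/8$ on the top and on the sides of $E$.
Furthermore,
\[
D^2P=\Big(D^2g-\frac\delta4I+\big(C_2\tau r-\delta^{-1}h\big)D^2\gamma\Big)\oplus0
+\delta^{-1}Dh\otimes Dh,
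\]
and $|Dh-e_n|\leq Cr$.
Using \eqref{eq.delta} at the origin and $|\psi(x)-\psi(0)|\leq Cr$, we find
\[
F(D^2P,\psi)\geq\delta-\frac\delta4-C\om(r)-C\tau r>0
\quad\text{in}\ E,
\]
provided that $c_0$ is small; note that $r\leq\tau r<c_0$.
Thus $L(u-P)<0$ in $E\cap\Om$ by \eqref{eq.concavity}.

Set $W_r:=\min\{1,8(u-P)/(\delta r^2)\}$ in $E$, and $W_r:=1$ elsewhere.
This function is continuous and satisfies (a) and (b).
For $x_n<r/\tau$, \eqref{eq.separation} gives $W_r(0,x_n)\leq C\tau x_n/r$.
For $x_n\geq r/\tau$, the same bound holds because $W_r\leq1$.
Since $\tau r<1$, this is (c).
\end{proof}

\medskip

We now add up these barriers.

\begin{lemma}[Key lemma]\label{lem.key}
Under the assumption \eqref{eq.tau},
\[
|b(y)|\leq C+C\mu(\tau)\tau,
\]
where $\mu$ is defined in \eqref{eq.intro}.
\end{lemma}

\begin{proof}
Fix $i<n$. Following \cite{CNS85}, consider the vector field
$T:=\p_i+\kappa_i(x_i\p_n-x_n\p_i)$, and put
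\[
v:=Tu-\sum_{j<n}g_{ij}(0)x_j.
\]
Since $T$ generates rigid motions, $Lv=-F_z\,T\psi$. Therefore
\[
|Lv|+|v|\leq C\quad\text{in}\ U,
\qquad v(0)=0,\qquad v_n(0)=u_{in}(0).
\]
On the boundary we have $g_i=u_i+\gamma_iu_n$, and so
\[
v=\Big(g_i-\sum_{j<n}g_{ij}(0)x_j\Big)+(\kappa_ix_i-\gamma_i)u_n-\kappa_i\gamma u_i.
\]
Hence
\begin{equation}\label{eq.v-boundary}
|v|\leq C|x'|\,\om(|x'|)\quad\text{on}\ \p\Om\cap\ol U.
\end{equation}

Put $r_j:=2^{-j}$, and recall that $R=r_{j_0}$. For $J>j_0$, let
\[
\Psi_J:=C_3\Big(V_y+\sum_{j=j_0+1}^Jr_j\om(r_j)W_{r_j}+r_J\om(r_J)\Big).
\]
We claim that $|v|\leq\Psi_J$ in $U$ for a large $C_3$ independent of $J$ and $\tau$.

First consider $\p U$. On the spherical part, $V_y\geq R^2$.
At a point of $\p\Om$ with $r_j\leq|x'|\leq2r_j$ and $j_0<j\leq J$,
we have $W_{r_j}=1$, while $|v|\leq Cr_j\om(r_j)$ by \eqref{eq.v-boundary}.
Where $|x'|\leq r_J$, the constant term suffices.
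Thus $|v|\leq\Psi_J$ on $\p U$.

Next suppose that $\pm v-\Psi_J$ has a positive maximum at some $x_0\in U$.
Replace each $W_{r_j}$ by the function in Lemma \ref{lem.scale}(a),
and call the resulting sum $\widetilde\Psi$.
Then $\pm v-\widetilde\Psi$ has a local maximum at $x_0$, whereas
\[
L(\pm v-\widetilde\Psi)(x_0)\geq-C+2C_3>0.
\]
This proves the claim.

Restricting to the $x_n$-axis, applying Lemma \ref{lem.scale}(c),
and letting $J\to\infty$, we obtain
\[
|v(0,x_n)|\leq Cx_n\Big(1+\tau\sum_{j>j_0}\frac{\om(r_j)}{1+\tau r_j}\Big).
\]
Divide by $x_n$ and let $x_n\to0$.
\end{proof}

\section{The Pogorelov-type inequality and the nondegeneracy estimate}

The first lemma of this section will supply the assumption \eqref{eq.tau}.
We return to the original coordinates and use the cutoff
\[
\eta:=R^2-V_0,
\qquad
D:=\{x\in\ol\Om\cap\ol{B_{2R}}:\eta(x)\geq0\}.
\]
By Lemma \ref{lem.Guan}, $D\subset\ol{B_R}$ and
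\begin{equation}\label{eq.eta}
\eta(0)=R^2,\qquad\eta\leq1,\qquad|D\eta|\leq C,\qquad L\eta\geq2.
\end{equation}
The computation is that of Chou--Wang \cite{CW01},
with the division of the indices used by Qiu--Yan \cite[Section 6]{QY26}.

\begin{lemma}[Pogorelov-type inequality]\label{lem.Pogorelov}
We have
\[
\max_D\eta^6|D^2u|\leq C\Big(1+\max_{D\cap\p\Om}\eta^6|D^2u|\Big).
\]
\end{lemma}

\begin{proof}
Let $\Phi:=\eta^6\lambda_1e^{\beta|Du|^2/2}$, where $\beta\in(0,1)$ will be small.
In view of \eqref{eq.trace}, it suffices to show that $\Phi$
cannot attain its maximum over $D$ at a point $x_0\in\Om$
where $\eta\lambda_1\geq C_0$, for a large constant $C_0$.
Suppose that it does. Then
\[
\phi:=\log\Phi(x_0)-6\log\eta-\frac\beta2|Du|^2
\]
touches $\log\lambda_1$ from above at $x_0$.
We compute at $x_0$, in coordinates where $D^2u$ is diagonal with
$\lambda_1=\dots=\lambda_m>\lambda_{m+1}\geq\dots\geq\lambda_n$,
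and write $F_i:=F^{ii}$.

By \cite[Lemma 5]{BCD17}, we have $u_{pqi}=\lambda_1\phi_i\delta_{pq}$ for $p,q\leq m$,
so that $\phi_p=0$ for $2\leq p\leq m$, and
\[
\phi_{ii}\geq\frac{u_{11ii}}{\lambda_1}
+\frac2{\lambda_1}\sum_{p>m}\frac{u_{1pi}^2}{\lambda_1-\lambda_p}-\phi_i^2.
\]
Differentiating \eqref{eq.F} twice and using concavity and invariance gives
\[
\sum_iF_iu_{11ii}\geq2\sum_{p>m}\frac{F_p-F_1}{\lambda_1-\lambda_p}u_{11p}^2-C.
\]
Let $\mathcal I:=\{i\geq2:\lambda_i\geq-\lambda_1/2\}$.
The last two inequalities imply
\begin{equation}\label{eq.Jacobi}
\begin{aligned}
L\phi
&\geq-F_1\phi_1^2+\sum_{p>m}\frac{\lambda_1+\lambda_p}{\lambda_1-\lambda_p}F_p\phi_p^2-\frac C{\lambda_1}\\
&\geq\frac13\sum_{i\in\mathcal I}F_i\phi_i^2-\sum_{i\notin\mathcal I}F_i\phi_i^2-\frac C{C_0}.
\end{aligned}
\end{equation}
On the other hand, $\phi_i=-6\eta_i/\eta-\beta u_i\lambda_i$.
By \eqref{eq.eta} and $|Lu_j|\leq C$,
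\begin{equation}\label{eq.Lphi}
L\phi\leq-12+C\beta+6\sum_iF_i\frac{\eta_i^2}{\eta^2}-\beta\sum_iF_i\lambda_i^2.
\end{equation}
For $i\in\mathcal I$, we use
\[
\frac{6\eta_i^2}{\eta^2}=\frac16(\phi_i+\beta u_i\lambda_i)^2
\leq\frac13\phi_i^2+C\beta^2\lambda_i^2.
\]
For $i\notin\mathcal I$, we have $\eta|\lambda_i|\geq C_0/2$, and hence
\[
\frac{6\eta_i^2}{\eta^2}+\phi_i^2\leq C(\beta^2+C_0^{-2})\lambda_i^2.
\]
Comparing \eqref{eq.Jacobi} with \eqref{eq.Lphi}, we arrive at
\[
12-C\beta-CC_0^{-1}\leq\big(C\beta^2+CC_0^{-2}-\beta\big)\sum_iF_i\lambda_i^2.
\]
This is false if $\beta$ is chosen small and then $C_0$ large.
\end{proof}

\medskip

The second lemma derives \eqref{eq.delta} from $C^3$ data.
Its proof uses Lemma \ref{lem.Guan}, but none of the results that assume \eqref{eq.delta}.

\begin{lemma}[Nondegeneracy estimate]\label{lem.nondegeneracy}
Let $F$ satisfy \eqref{eq.structure} and \eqref{eq.quadratic}.
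Let $\Om$ be a bounded $C^3$ domain, $\vp\in C^3(\ol\Om)$ and $0<\psi\in C^2(\ol\Om)$.
Suppose that $u\in C^4(\Om)\cap C^2(\ol\Om)$ solves \eqref{eq.F},
that $\ul u\leq u$ is a subsolution in $C^{2,\om}(\ol\Om)$,
and that $u=\ul u=\vp$ on $\p\Om$.
Then \eqref{eq.delta} holds on all of $\p\Om$, with $\delta>0$ depending only on
$\Om$, $\vp$, $K$, $\theta$, $\min\psi$ and the constants in \eqref{eq.quadratic}.
\end{lemma}

\begin{proof}
Here constants depend only on the quantities just listed.
Extend $H:=D^2\vp$ and $S:=-D^2d$ to $C^1$ matrix fields in a neighborhood of $\p\Om$.
Let $H_\rho$ and $S_\rho$ be their mollifications at scale $\rho$ by an even kernel.
Their $C^1$ norms are bounded. Since $DH$ and $DS$ are uniformly continuous,
there is $\ve=\ve(\rho)\geq\rho$, tending to zero with $\rho$, such that
\[
|H-H_\rho|+|S-S_\rho|\leq\ve\rho,
\qquad
|D^2H_\rho|+|D^2S_\rho|\leq\ve/\rho.
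\]
On $\p\Om$, put
\[
p:=(u-\vp)_\nu,\qquad\ul p:=(\ul u-\vp)_\nu\leq p,
\]
and let $B^\rho$ and $\ul B^\rho$ be the restrictions to $T\p\Om$
of $H_\rho-pS_\rho$ and $H_\rho-\ul pS_\rho$.
By \eqref{eq.tangential},
\begin{equation}\label{eq.mollified}
|B^\rho-B_u|+|\ul B^\rho-B_{\ul u}|\leq C\ve\rho.
\end{equation}
Let $s\geq K+1$, and let $y\in\p\Om$ be a point where
$F(B^\rho\oplus s,\psi)$ attains its minimum $m$.
We claim that, for small $\rho$,
\begin{equation}\label{eq.claim}
m\geq\theta/2
\quad\text{or}\quad
u_{\nu\nu}(y)\leq t:=C_4\ve/\rho,
\end{equation}
where $C_4\geq K+1$ is independent of $s$ and $\rho$.

Suppose that $m<\theta/2$.
Choose a $C^2$ orthonormal tangent frame $e_1,\dots,e_{n-1}$ near $y$, and set
\[
h:=\sum_{i,j<n}F^{ij}H_\rho(e_i,e_j)+F_z\psi,
\qquad
\chi:=\sum_{i,j<n}F^{ij}S_\rho(e_i,e_j),
\]
where the derivatives of $F$ are frozen at $(B^\rho(y)\oplus s,\psi(y))$.
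These functions have $C^1$ norms at most $C$ and $C^2$ norms at most $C\ve/\rho$.
Concavity and the choice of $y$ give
\begin{equation}\label{eq.minimum}
h-p\chi\geq(h-p\chi)(y)\quad\text{on}\ \p\Om\ \text{near}\ y.
\end{equation}
Concavity, \eqref{eq.sub-nondegenerate} and \eqref{eq.mollified} also give
\[
(p-\ul p)(y)\,\chi(y)\geq F\big(\ul B^\rho(y)\oplus s,\psi(y)\big)-m\geq\theta/4.
\]
Since $0\leq p-\ul p\leq C$, we have $\chi\geq c$ in a neighborhood of $y$ of uniform size.
There \eqref{eq.minimum} bounds $p$ from above by a function
of $C^2$ norm at most $C\ve/\rho$, with equality at $y$.

Take coordinates with origin at $y$ and with $\nu(y)$ as the $n$-th axis.
On $\p\Om$ we have $u_n=\vp_n+p\,\nu\cdot\nu(y)$.
Hence there is an affine function $\Lambda(x')$, with bounded coefficients
and $\Lambda(0)=u_n(0)$, such that
\[
u_n-\Lambda\leq C(\ve/\rho)|x|^2\quad\text{on}\ \p\Om\cap B_c(y).
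\]
Moreover, $|u_n-\Lambda|+|L(u_n-\Lambda)|\leq C$ in $\Om\cap B_c(y)$.
The maximum principle yields $u_n-\Lambda\leq C(\ve/\rho)V_y$ there.
Differentiating along the $n$-th axis at $y$ proves \eqref{eq.claim}.

Now choose $s:=2t$.
In the second case of \eqref{eq.claim},
the reflection argument used for \eqref{eq.sub-nondegenerate}
gives $F(B_u(y)\oplus t,\psi(y))\geq0$.
Integrating \eqref{eq.quadratic} from $t$ to $2t$, we get
$F(B_u(y)\oplus s,\psi(y))\geq c/t$.
In either case, \eqref{eq.mollified} and the minimality of $m$ imply
\[
F(B_u\oplus s,\psi)\geq\min\Big\{\frac\theta2,\frac{c\rho}\ve\Big\}-C\ve\rho
\quad\text{on}\ \p\Om.
\]
Since $\ve(\rho)\to0$, the right-hand side is positive for a fixed small $\rho$.
This gives \eqref{eq.delta}.
\end{proof}

\section{Boundary Hessian estimates}

We can now prove the three theorems.

\begin{proof}[Proof of Theorem \ref{thm.local}]
We argue for any $F$ satisfying \eqref{eq.structure}. Let
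\[
M:=\max_{D\cap\p\Om}\eta^6(1+|b|^2)\geq R^{12}.
\]
Let $y$ be a maximum point, and put $\tau:=(1+|b(y)|^2)^{1/2}$.
Lemmas \ref{lem.normal} and \ref{lem.Pogorelov} give
\begin{equation}\label{eq.M}
\eta^6|D^2u|\leq CM=C\eta(y)^6\tau^2\quad\text{in}\ D.
\end{equation}
If $\tau\eta(y)\leq1$, then $M\leq1$.
Otherwise, by \eqref{eq.eta}, we have $\eta\geq\eta(y)/2$ in $\ol\Om\cap B_{c/\tau}(y)$.
Then \eqref{eq.M} and the definition of $M$ show that \eqref{eq.tau} holds with $N=C$.
By Lemma \ref{lem.key},
\[
\tau\leq C+C\mu(\tau)\tau.
\]
Since $\sum_j\om(2^{-j})<\infty$, dominated convergence gives $\mu(\tau)\to0$ as $\tau\to\infty$.
Thus $\tau\leq C$, and $M\leq C$ in both cases.
Finally, $\eta\geq R^2/2$ in $\ol\Om\cap B_{r_0}$ for some $r_0\geq c$,
and \eqref{eq.M} gives the estimate.
\end{proof}

\medskip

For existence we use the following theorem of Safonov \cite{Saf89}.
Let $G(A,x)$ be concave and uniformly elliptic in $A$, and uniformly Lipschitz in $x$.
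Then the Dirichlet problem for $G(D^2u,x)=0$
on a bounded $C^{2,\alpha}$ domain with $C^{2,\alpha}$ boundary values
has a unique solution in $C^{2,\alpha'}(\ol\Om)$.
The exponent $\alpha'\in(0,\alpha]$ and the norm of the solution
are controlled by the ellipticity constants and the data.

\begin{proof}[Proof of Theorems \ref{thm.Schauder} and \ref{thm.C3}]
A solution in $C^{2,\alpha}(\ol\Om)$ is both a subsolution and a supersolution,
and it is nondegenerate by \eqref{eq.sub-nondegenerate}.
So the conditions are necessary. We prove their sufficiency in three steps,
and then treat uniformly $(k-1)$-convex domains.

\textit{Step 1. Approximation.}
Choose smooth functions $\psi_\ve$, bounded in $C^2(\ol\Om)$, with $|\psi_\ve-\psi|\leq\ve$.
For small $\ve>0$, put
\[
F_\ve(A,z):=(1-\ve)F(A,z)+\frac\ve n\tr A.
\]
This operator is uniformly elliptic.
It satisfies \eqref{eq.structure} and \eqref{eq.quadratic},
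with $\theta$ and the other constants independent of $\ve$.
By Safonov's theorem and interior Schauder theory,
there is $u_\ve\in C^\infty(\Om)\cap C^2(\ol\Om)$ such that
\[
F_\ve(D^2u_\ve,\psi_\ve)=0\quad\text{in}\ \Om,
\qquad u_\ve=\vp\quad\text{on}\ \p\Om.
\]
Let $\zeta\in C^{2,\alpha}(\ol\Om)$ solve
$F^{ij}(D^2\ul u,\psi)\zeta_{ij}=1$ with zero boundary values.
For a fixed large $C_5$, the function $\ul u_\ve:=\ul u+C_5\ve\zeta$ satisfies
\[
F_\ve(D^2\ul u_\ve,\psi_\ve)\geq C_5\ve-C\ve-CC_5^2\ve^2\geq0
\]
when $\ve$ is small. Hence $\ul u_\ve\leq u_\ve$.
By \eqref{eq.trace}, $u_\ve$ also lies below
the solution of $\Delta h=-C$ with boundary values $\vp$.
This bounds $u_\ve$ in $\Om$ and $Du_\ve$ on $\p\Om$.
Since $|L\p_ju_\ve|\leq C$ and $L|x|^2=2$,
the maximum principle gives $\|u_\ve\|_{C^1(\ol\Om)}\leq C$.

\textit{Step 2. Nondegeneracy.}
We show that $u_\ve$ satisfies \eqref{eq.delta} for $F_\ve$,
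with $\delta$ independent of $\ve$.
In the setting of Theorem \ref{thm.C3}, this is Lemma \ref{lem.nondegeneracy}.

In the setting of Theorem \ref{thm.Schauder}, the construction of Step 1
also gives supersolutions $\ol u_\ve\geq u_\ve$ with boundary values $\vp$,
converging to $\ol u$ in $C^2(\ol\Om)$.
By \eqref{eq.sub-nondegenerate}, the assumption on $\ol u$ and the compactness of $\p\Om$,
both $\ul u_\ve$ and $\ol u_\ve$ satisfy \eqref{eq.delta} with a fixed $\delta$.
The normal derivative of $u_\ve$ lies between theirs.
By \eqref{eq.tangential}, $B_{u_\ve}$ is therefore, at each point,
a convex combination of $B_{\ul u_\ve}$ and $B_{\ol u_\ve}$.
The assertion follows from concavity.

\textit{Step 3. Passage to the limit.}
We proved Theorem \ref{thm.local} with constants
that depend on the operator only through $K$ and $\theta$.
It thus gives $|D^2u_\ve|\leq C$ on $\p\Om$.
Concavity gives $L\Delta u_\ve\geq-C$.
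The maximum principle for $\Delta u_\ve+C|x|^2$ and \eqref{eq.trace} then yield
\[
|D^2u_\ve|\leq C\quad\text{in}\ \ol\Om.
\]
On this bounded set of matrices, the ellipticity constants of $F_\ve$ are independent of $\ve$.
Replace $F_\ve$ by the infimum of its tangent planes over that set.
Safonov's estimate bounds $u_\ve$ in $C^{2,\alpha'}(\ol\Om)$ for a fixed $\alpha'>0$.
A subsequence converges to a solution $u\in C^{2,\alpha'}(\ol\Om)$ of \eqref{eq.Dirichlet}.

For any $x_0\in\ol\Om$, Taylor expansion of $F$ gives
\[
F^{ij}\big(D^2u(x_0),\psi(x_0)\big)\big(u_{ij}(x)-u_{ij}(x_0)\big)
=O\big(|x-x_0|^{\min\{2\alpha',1\}}\big),
\]
uniformly in $x_0$.
The pointwise Schauder estimates for constant coefficients
show that $u\in C^{2,\min\{2\alpha',\alpha\}}(\ol\Om)$.
After finitely many repetitions, $u\in C^{2,\alpha}(\ol\Om)$.

\medskip

Finally, let $\Om$ be uniformly $(k-1)$-convex and of class $C^{2,\alpha}$.
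We recall the construction of a subsolution from \cite{CNS85}.
For large $N$, the function $Nd^2-d$ is $k$-convex in a collar of $\p\Om$.
Compose it with a smooth nondecreasing convex function
that is the identity near $0$ and is constant below a small negative level.
Extend the result by that constant, and add a small multiple of $\xi|x|^2$,
where $\xi\in C_c^\infty(\Om)$ equals one near the set where the extension is constant.
This gives $\rho\in C^{2,\alpha}(\ol\Om)$ with $\rho=0$ on $\p\Om$
and $D^2\rho\in\Gamma_k$ on $\ol\Om$.
Then $\vp+C\rho$ is a subsolution for large $C$,
which proves the last assertion of Theorem \ref{thm.C3}.

If $\ell=0$ and $\vp=0$, let $\ol u\in C^{2,\alpha}(\ol\Om)$
solve $\Delta\ol u=c$ with zero boundary values.
For small $c>0$, it is a supersolution by Maclaurin's inequality.
Hopf's lemma gives $\ol u_\nu<0$.
By \eqref{eq.tangential}, $B_{\ol u}$ is then a positive multiple
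of the second fundamental form, so $B_{\ol u}\in\Gamma_{k-1}$.
For $\ell=0$ this is \eqref{eq.nondegenerate},
and the last assertion of Theorem \ref{thm.Schauder} follows.
\end{proof}

\begin{thebibliography}{BCD17}

\bibitem[BCD17]{BCD17}
S. Brendle, K. Choi, and P. Daskalopoulos,
Asymptotic behavior of flows by powers of the Gaussian curvature,
Acta Math., 219 (2017), 1--16.

\bibitem[CNS85]{CNS85}
L. Caffarelli, L. Nirenberg, and J. Spruck,
The Dirichlet problem for nonlinear second-order elliptic equations.
III. Functions of the eigenvalues of the Hessian,
Acta Math., 155 (1985), 261--301.

\bibitem[CW01]{CW01}
K.-S. Chou and X.-J. Wang,
A variational theory of the Hessian equation,
Comm. Pure Appl. Math., 54 (2001), 1029--1064.

\bibitem[G94]{G94}
B. Guan,
The Dirichlet problem for a class of fully nonlinear elliptic equations,
Comm. Partial Differential Equations, 19 (1994), 399--416.

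\bibitem[G23]{G23}
B. Guan,
The Dirichlet problem for fully nonlinear elliptic equations on Riemannian manifolds,
Adv. Math., 415 (2023), Paper No. 108899.

\bibitem[HLT26]{HLT26}
J.-Y. Hung, J. Liu, and N. S. Trudinger,
A new approach to interior estimates for fully nonlinear elliptic equations,
arXiv:2610.15457 (2026).

\bibitem[LW26]{LW26}
Z. Li and K. Wu,
Interior Hessian estimates for $k$-convex solutions of Hessian quotient equations,
arXiv:2610.18252 (2026).

\bibitem[LY26]{LY26}
J. Lu and J. Yan,
Interior estimates for inhomogeneous Hessian quotient equations,
arXiv:2612.24198 (2026).

\bibitem[Lu25]{Lu25}
S. Lu,
Interior $C^2$ estimate for Hessian quotient equation in general dimension,
Ann. PDE, 11 (2025), Paper No. 17.

\bibitem[P78]{P78}
A. V. Pogorelov,
The Minkowski multidimensional problem,
Halsted Press, New York--Toronto--London, 1978.

\bibitem[QY26]{QY26}
G. Qiu and J. Yan,
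Interior estimates for Hessian quotient equations,
arXiv:2609.24549 (2026).

\bibitem[Saf89]{Saf89}
M. V. Safonov,
On the classical solution of nonlinear elliptic equations of second order,
Math. USSR-Izv., 33 (1989), 597--612.

\bibitem[Sav13]{Sav13}
O. Savin,
Pointwise $C^{2,\alpha}$ estimates at the boundary for the Monge--Amp\`ere equation,
J. Amer. Math. Soc., 26 (2013), 63--99.

\bibitem[T95]{T95}
N. S. Trudinger,
On the Dirichlet problem for Hessian equations,
Acta Math., 175 (1995), 151--164.

\bibitem[TW08]{TW08}
N. S. Trudinger and X.-J. Wang,
Boundary regularity for the Monge--Amp\`ere and affine maximal surface equations,
Ann. of Math., 167 (2008), 993--1028.

\bibitem[U90]{U90}
J. I. E. Urbas,
On the existence of nonclassical solutions
for two classes of fully nonlinear elliptic equations,
Indiana Univ. Math. J., 39 (1990), 355--382.

\bibitem[W96]{W96}
X.-J. Wang,
Regularity for Monge--Amp\`ere equation near the boundary,
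Analysis, 16 (1996), 101--107.

\bibitem[Wu26]{Wu26}
K. Wu,
Interior Hessian estimates for $k$-convex solutions
of Hessian quotient equations with $2k>n$,
arXiv:2609.23006 (2026).

\end{thebibliography}
\end{document}
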